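\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath,amsfonts,url}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\trop}{{\rm trop}}

\title{Zero-cycles and gonality of general abelian varieties\\ in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that, in any characteristic, a very general principally polarized abelian variety of dimension $g$ has gonality greater than $1+(g-1)^2/36$. More generally, an effective zero-cycle with at most this number of points, counted without multiplicities, cannot move in its rational equivalence class. The proof takes place on a totally degenerate abelian variety. Holomorphic forms are replaced by invariants of zero-cycles built from the exterior algebra of the value group.
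\end{abstract}

\section{Introduction}

By the gonality of a projective variety we mean, as in \cite{voisin}, the least gonality of the normalizations of its irreducible curves. Translating a curve shows that, for an abelian variety, this is the covering gonality of \cite{bdelu}. We work over an uncountable algebraically closed field $\Omega$ of arbitrary characteristic. A principally polarized abelian variety over $\Omega$ is called very general if its moduli point lies on no proper closed subset of $\mathcal{A}_g$ defined over the prime field. Our main result is a quadratic lower bound for its gonality, independent of the characteristic.

\begin{theo}\label{theogon}
Let $A$ be a very general principally polarized abelian variety of dimension $g$, in any characteristic, and let $k\geq 2$. If
$$g\geq 6\sqrt{k-1}+1,$$
then $A$ has gonality at least $k+1$.
\end{theo}

Thus every curve in $A$ has gonality greater than $1+(g-1)^2/36$.

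Over $\mathbb{C}$, the subject starts with Pirola's theorem \cite{pirola} that a very general abelian variety of dimension $\geq3$ contains no hyperelliptic curve. Alzati and Pirola \cite{alzatipirola} treated trigonal curves. Answering a question of \cite{bdelu}, Voisin \cite[Theorem 0.1]{voisin} reached the conclusion of Theorem \ref{theogon} for
$$g\geq 2^{k-2}(2k-1)+(2^{k-2}-1)(k-2),$$
and conjectured that $g\geq 2k-1$ suffices. The best published bound is due to Martin \cite{martin}, who proved this conjecture, with $g\geq 2k-2$ for $k\geq3$. Theorem \ref{theogon} improves on it for $k\geq 12$. In positive characteristic, the hyperelliptic case was studied by de Jong and Oort \cite{dejongoort}.

The proofs in \cite{alzatipirola}, \cite{voisin}, \cite{martin} rely on Mumford's theorem \cite{mumford} on holomorphic forms and rational equivalence. In characteristic $p$, differential forms vanish under Frobenius pull-back, so these arguments do not carry over. The main point of the present paper is that a quadratic bound can be obtained without differential forms.

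As in \cite{voisin}, the statement on gonality follows from a statement on zero-cycles. We denote by $\CH_0(A)$ the Chow group with $\Q$-coefficients and by $\{x\}$ the class of a point $x$.

\begin{theo}\label{theoorbit}
Let $m\geq2$ and let $A$ be a very general principally polarized abelian variety of dimension $g\geq 3m-1$, in any characteristic. Let $k\leq \frac{m^2}{4}+1$ and let $n_1,\ldots,n_k$ be positive integers. Then no fiber of the map
$$A^k\rightarrow \CH_0(A),\qquad (x_1,\ldots,x_k)\mapsto \sum_i n_i\{x_i\}$$
contains a curve.
\end{theo}

For $n_1=\dots=n_k=1$, this says that $A$ has no positive dimensional orbit of degree $k$ for rational equivalence. Voisin suggested in \cite[Remark 0.6]{voisin} that a dimension of order $\sqrt{k}$ should be enough for this to hold for the orbit of $k\{0_A\}$. Theorem \ref{theoorbit} gives this for all orbits. Both theorems are invariant under isogeny, so over $\mathbb{C}$ they hold for every polarization type.

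Theorem \ref{theoorbit} implies Theorem \ref{theogon} as follows. Put $m=\lfloor (g+1)/3\rfloor$. Then $m\geq (g-1)/3\geq 2\sqrt{k-1}$, so $m\geq 2$ and $k\leq m^2/4+1$. Let $f:C\rightarrow A$ be a nonconstant morphism from a smooth projective curve, and let $\phi:C\rightarrow\mathbb{P}^1$ have degree $\leq k$ and inseparable degree $n$. Let $D\rightarrow \mathbb{P}^1$ be a normal closure of $\phi$, and let $\sigma_1,\ldots,\sigma_{k'}:D\rightarrow C$ be the morphisms over $\mathbb{P}^1$, where $k'\leq k$. The cycles $\sum_jn\{f\sigma_j(t)\}$, $t\in D$, are the images of the fibers of $\phi$. They are all rationally equivalent, which contradicts Theorem \ref{theoorbit}.

Let us describe the proof of Theorem \ref{theoorbit}. We may assume that $A$ is a totally degenerate abelian variety over a valued field, whose periods have $\Q$-linearly independent valuations. These valuations span a copy of $\Sym^2V$ in $\R$, where $V=\Q^g$. In Section \ref{sectrop} we attach to each subspace $W\subset V$ an invariant of zero-cycles modulo rational equivalence. A curve in an orbit then produces a finite graph, and each edge of the graph carries a linear relation between $k$ decomposable multivectors. In Section \ref{secdim} we deduce from these relations a dimension estimate which is linear in $k$. It says that a certain linear map $F_e:\Sym^2V\rightarrow\R$, attached to each oriented edge $e$, almost preserves the subspaces $WV$. This map is only defined up to adding a multiple of the inclusion. In Section \ref{secalg} we show how to remove this ambiguity when $k$ is small compared to $\dim\Sym^2V$. Summing the normalized maps over the graph gives a contradiction in Section \ref{secproof}.

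Several ingredients have close relatives in the literature. The invariants of Section \ref{sectrop} are akin to Zharkov's determinantal forms \cite{zharkov}, and to the tropical versions of Mumford's theorem in \cite{sheridansmith}, \cite{muniz}. Maximal degenerations are used to study curves on very general abelian varieties in \cite{egfs}. Lemma \ref{lespan} is a variant of a theorem of Bastianelli and Picoco \cite[Theorem 2.5]{bp}, and its induction step is a form of Lov\'asz's theorem on generic hyperplane sections \cite{lovasz}.

\section{Tropical invariants of zero-cycles\label{sectrop}}

All vector spaces, linear maps and exterior powers below are over $\Q$. In particular $\R$ is seen as an infinite dimensional $\Q$-vector space.

\subsection{A totally degenerate abelian variety}

Let $\mathbb{F}$ be the prime field of $\Omega$ and let $K=\overline{\mathbb{F}}((t^{\R}))$ be the field of Hahn series. It is complete and algebraically closed. Its valuation ${\rm val}:K^*\rightarrow\R$ is surjective and is trivial on $\overline{\mathbb{F}}$.

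Choose a positive definite real symmetric matrix $(q_{ij})$ of size $g$ whose entries $q_{ij}$, $i\leq j$, are linearly independent over $\Q$. Put $M=\Z^g$, $V=\Q^g$ and $E=\Sym^2V$. The linear map
$$E\rightarrow \R,\qquad ab\mapsto \sum_{i,j}a_iq_{ij}b_j$$
is injective, and we use it to regard $E$ as a subspace of $\R$. For subspaces $W,W'\subset V$, we denote by $WW'\subset E$ the span of the products $ab$ with $a\in W$, $b\in W'$. Thus $E/WV=\Sym^2(V/W)$.

Let $T=\mathbb{G}_{m,K}^g$, with character group $M$, and let $\Lambda\subset T(K)$ be generated by the points $(t^{q_{1j}},\ldots,t^{q_{gj}})$, $j=1,\ldots,g$. By non-archimedean uniformization \cite{bl}, the quotient $T^{an}/\Lambda$ is the analytification of a principally polarized abelian variety $A_0$ over $K$. Taking valuations of characters gives a map
$$\trop:A_0^{an}\rightarrow \Hom(V,\R)/M,$$
where $\nu\in M$ is identified with the linear map $a\mapsto a\nu\in E$.

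\begin{lemm}\label{legeneric}
The moduli point of $A_0$ is the generic point of $\mathcal{A}_g\otimes\mathbb{F}$.
\end{lemm}

\begin{proof}
Let $K_0\subset K$ be the algebraic closure of the residue field of this point. Then $A_0$ descends to $K_0$. Uniformization is compatible with the extension of complete fields $\widehat{K}_0\subset K$, so the $q_{ij}$ belong to ${\rm val}(\widehat{K}_0^*)={\rm val}(K_0^*)$. Elements with linearly independent valuations are algebraically independent over $\mathbb{F}$. Hence $K_0$ has transcendence degree at least $g(g+1)/2$. This is the dimension of $\mathcal{A}_g\otimes\mathbb{F}$, which is irreducible \cite{faltingschai}.
\end{proof}

\subsection{Tropicalization of curves}

If $e$ is an oriented edge of a metric graph, we write $o(e)$ for its origin, $\bar e$ for the opposite edge, and $l(e)>0$ for its length. We use the following standard facts.

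\begin{lemm}\label{lecurves}
Let $C$ be a smooth connected projective curve over $K$, let $f_1,\ldots,f_k:C\rightarrow A_0$ be morphisms, and let $\phi\in K(C)^*$. There are a finite connected metric graph $\Gamma$ without loops and a surjective map $r:C(K)\rightarrow\Gamma$ with the following properties.

(i) On $C(K)$ one has $\trop\circ f_i=\tau_i\circ r$, where $\tau_i:\Gamma\rightarrow\Hom(V,\R)/M$ is continuous, and is affine on each oriented edge $e$ with slope $v_i(e)\in\Hom(M,\Z)\subset V^*$. At each vertex $s$,
\begin{equation}\label{eqbal}
\sum_{o(e)=s}v_i(e)=0.
\end{equation}

(ii) If $v_i(e)=0$ for all $e$, then $f_i$ is constant.

(iii) The zeros and poles of $\phi$ are sent by $r$ to vertices. There is a continuous function $h:\Gamma\rightarrow\R$, affine on each oriented edge $e$ with slope $\sigma(e)\in\Z$, such that at each vertex $s$
$$\sum_{o(e)=s}\sigma(e)=-\sum_{r(x)=s}{\rm ord}_x\phi.$$
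\end{lemm}

\begin{proof}
Take for $\Gamma$ a skeleton of $C^{an}$, suitably subdivided, and for $r$ the retraction \cite{bpr}. It is surjective on $C(K)$ because the value group is $\R$. Statement (iii), with $h=-\log|\phi|$, is the slope formula \cite[Theorem 5.15]{bpr}.

The inverse image in $C^{an}$ of the open star of a vertex is simply connected. On it, $f_i$ lifts to $T^{an}$, so it is given by $g$ invertible analytic functions. The valuation of such a function is constant on open discs, and is affine with integer slope on open annuli. The sum of its slopes at the vertex is the degree of a principal divisor on the residual curve, hence is zero. This gives (i); see also \cite{br}. Finally, if $\tau_i$ is constant, then $f_i$ lifts to $T^{an}$ on the whole of $C^{an}$, hence is constant.
\end{proof}

\subsection{An analogue of Mumford's theorem}

Let $W\subset V$ be a subspace of dimension $w\geq2$, with basis $a_1,\ldots,a_w$. An element $c\in\Hom(V,\R)$ induces a linear map
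$$c_W:W\rightarrow \R/WV,$$
which only depends on $c$ modulo $M$. We set
$$\Psi_W(c)=\bigwedge_{j=1}^w\big(a_j+c_W(a_j)\big)\in\bigwedge\nolimits^w(W\oplus\R/WV).$$
A form $v\in V^*$ defines a linear form on $W\oplus\R/WV$ which vanishes on the second summand. Contracting by it, we set
$$\pi_W(v,c)=\iota_v\Psi_W(c)\in\bigwedge\nolimits^{w-1}(W\oplus\R/WV).$$
This is linear in $v$. If $v_{\mid W}=0$, it vanishes. Otherwise it is a nonzero decomposable multivector, associated with the graph of $c_W$ over $W\cap{\rm Ker}\,v$. For $l\in\R$ we have
\begin{equation}\label{eqmove}
\Psi_W(c+lv)=\Psi_W(c)+l\wedge\pi_W(v,c),\qquad \pi_W(v,c+lv)=\pi_W(v,c),
\end{equation}
where $l$ on the right is taken modulo $WV$. Indeed, a change of basis multiplies everything by the same scalar, and (\ref{eqmove}) is clear when $v(a_j)=0$ for $j\geq2$.

\begin{prop}\label{promumford}
The assignment $\{x\}\mapsto\Psi_W(\trop\,x)$ defines a linear map on $\CH_0(A_0)$.
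\end{prop}

\begin{proof}
Let $f:C\rightarrow A_0$ and $\phi\in K(C)^*$. We apply Lemma \ref{lecurves} and drop the index $i$. Put $\Psi(s)=\Psi_W(\tau(s))$ and $\pi(e)=\pi_W(v(e),\tau(o(e)))$. By (\ref{eqmove}) and (\ref{eqbal}),
$$\Psi(o(\bar e))-\Psi(o(e))=l(e)\wedge\pi(e),\qquad \pi(\bar e)=-\pi(e),\qquad\sum_{o(e)=s}\pi(e)=0.$$
Denote by $\sum'$ a sum over the edges, with one orientation chosen for each. Then
\begin{align*}
\sum_x{\rm ord}_x(\phi)\,\Psi_W(\trop f(x))&={\sum}'\sigma(e)\big(\Psi(o(\bar e))-\Psi(o(e))\big)\\
&={\sum}'\big(h(o(\bar e))-h(o(e))\big)\wedge\pi(e)\\
&=-\sum_sh(s)\wedge\sum_{o(e)=s}\pi(e)=0.\qedhere
\end{align*}
\end{proof}

\begin{coro}\label{cororel}
In the situation of Lemma \ref{lecurves}, assume that the class of $\sum_in_i\{f_i(x)\}$ in $\CH_0(A_0)$ does not depend on $x\in C(K)$. Then for every $W$ and every oriented edge $e$ with origin $s$,
$$\sum_{i=1}^k\pi_W\big(n_iv_i(e),\tau_i(s)\big)=0.$$
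\end{coro}

\begin{proof}
Call $P$ the left hand side. Since $r$ is surjective, Proposition \ref{promumford} shows that $\sum_in_i\Psi_W\circ\tau_i$ is constant on $\Gamma$. By (\ref{eqmove}), we get $l\wedge P=0$ for all $l\in[0,l(e)]$. These numbers $l$ span the infinite dimensional space $\R/WV$, so $P=0$.
\end{proof}

\section{A dimension estimate\label{secdim}}

In this section and the next, ``general'' means ``in a nonempty Zariski open set''. The parameter spaces involved are products of affine spaces and Grassmannians, so their $\Q$-points are Zariski dense. In each argument, the real numbers which occur lie in a fixed finite dimensional subspace of $\R$.

\begin{lemm}\label{lespan}
Let $U$ be a vector space and let $d\geq1$. Let $p_1,\ldots,p_n\in\bigwedge^dU$ be nonzero decomposable multivectors, with associated $d$-dimensional subspaces $N_i\subset U$. Assume that $\sum_ip_i=0$ and that no proper nonempty subsum vanishes. Then
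$$\dim\,(N_1+\dots+N_n)\leq d+n-2.$$
\end{lemm}

\begin{proof}
We argue by induction on $d$, the case $d=1$ being clear. Let $d\geq2$. We may assume $U=\sum_iN_i$. Let $\xi\in U^*$ be general, and put
$$p_i'=\iota_\xi p_i,\qquad N_i'=N_i\cap{\rm Ker}\,\xi,\qquad U'=\sum_iN_i'.$$
A nonzero $d$-vector has nonzero contraction with a general $\xi$, so the $p_i'$ satisfy the assumptions of the lemma. Hence $\dim U'\leq d+n-3$, and it suffices to prove that $\dim U/U'\leq1$.

Choose $u_i\in N_i$ with $\xi(u_i)=1$, and let $\bar u_i$ be its class in $U/U'$. Let $\mathcal{R}$ be the kernel of the sum map $\bigoplus_iN_i'\rightarrow U$. As $\xi$ is general, the rank of this map is locally constant in $\xi$. So every $(y_i)\in\mathcal{R}$ extends to first order when $\xi$ is deformed to $\xi+\epsilon\eta$, for any $\eta\in U^*$. This means that there are $z_i\in N_i$ with
$$\sum_iz_i=0,\qquad \xi(z_i)+\eta(y_i)=0.$$
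The class of $z_i$ in $U/U'$ is $-\eta(y_i)\bar u_i$. Thus $\sum_i\eta(y_i)\bar u_i=0$ for all $\eta$. Equivalently, $\sum_i\psi(\bar u_i)y_i=0$ for all linear forms $\psi$ on $U/U'$.

So $\mathcal{R}$ is stable under multiplication by the functions $i\mapsto\psi(\bar u_i)$. The algebra they generate contains the indicator functions of the level sets $I$ of the map $i\mapsto\bar u_i$. It follows that $U'$ is the direct sum of the spaces $U'_I=\sum_{i\in I}N_i'$. We have $p_i'\in\bigwedge^{d-1}U'_I$ for $i\in I$, and $d-1\geq1$. The relation $\sum_ip'_i=0$ therefore gives $\sum_{i\in I}p_i'=0$ for each $I$. Hence there is only one level set, and $\bar u_1$ spans $U/U'$.
\end{proof}

\begin{prop}\label{prodim}
Let $k\geq2$ and $2\leq w\leq g$. Let $c_1,\ldots,c_k\in\Hom(V,\R)$, and let $\mathcal{V}\subset (V^*)^k$ be a linear subspace. Assume that
$$\sum_i\pi_W(v_i,c_i)=0$$
for all $(v_i)\in\mathcal{V}$ and all $W\subset V$ of dimension $w$. Then for each such $W$ there is a subspace $S(W)\subset\R$ containing $WV$, with $\dim S(W)/WV\leq 2k-3$, such that
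$$\sum_ic_i(a)v_i(b)\in S(W)\quad\text{for all } a\in W,\ b\in V,\ (v_i)\in\mathcal{V}.$$
\end{prop}

\begin{proof}
Given a partition $\mathcal{P}$ of $\{1,\ldots,k\}$, let $S_{\mathcal{P}}(W)$ be spanned by $WV$ and by the differences $c_i(a)-c_j(a)$, where $a\in W$ and $i,j$ lie in the same part. We first show that for each pair $((v_i),W)$ there is a partition $\mathcal{P}$ such that
\begin{equation}\label{eqpart}
\sum_{i\in J}v_{i\mid W}=0\ \text{ for all }J\in\mathcal{P},\qquad\dim S_{\mathcal{P}}(W)/WV\leq 2k-3.
\end{equation}
Put each index $i$ with $v_{i\mid W}=0$ in a part of its own. Divide the other indices into minimal nonempty sets $J$ such that $\sum_{i\in J}\pi_W(v_i,c_i)=0$. The component of this relation in $\bigwedge^{w-1}W$ gives $\sum_{i\in J}v_{i\mid W}=0$.

Fix such a set $J$. Let $\widetilde N_i\subset W\oplus\R/WV$ be the graph of $(c_i)_W$. The subspace $N_i$ associated with $\pi_W(v_i,c_i)$ is a hyperplane of $\widetilde N_i$. By Lemma \ref{lespan} with $d=w-1$,
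$$\dim\sum_{i\in J}\widetilde N_i\leq |J|+\dim\sum_{i\in J}N_i\leq w+2|J|-3.$$
The space on the left surjects onto $W$, and the kernel contains the classes of the $c_i(a)-c_j(a)$ for $a\in W$, $i,j\in J$. These classes thus span a space of dimension at most $2|J|-3$. Summing over $J$ proves (\ref{eqpart}).

For fixed $\mathcal{P}$, the conditions (\ref{eqpart}) are Zariski closed on the irreducible variety $\mathcal{V}\times{\rm Grass}(w,V)$. There are finitely many partitions, so one of them satisfies (\ref{eqpart}) for all pairs. For this partition, $\sum_{i\in J}v_i$ vanishes on every $W$, hence is zero in $V^*$. Choosing an index $j(J)$ in each part, we get
$$\sum_ic_i(a)v_i(b)=\sum_{J}\sum_{i\in J}\big(c_i(a)-c_{j(J)}(a)\big)v_i(b)\in S_{\mathcal{P}}(W)$$
for $a\in W$ and $b\in V$. We take $S(W)=S_{\mathcal{P}}(W)$.
\end{proof}

\section{Linear maps which almost preserve the subspaces $WV$\label{secalg}}

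We call a linear map $E\rightarrow\R$ \emph{scalar} if it is a rational multiple of the inclusion. The first lemma will allow us to symmetrize the bilinear maps of Proposition \ref{prodim}.

\begin{lemm}\label{lesym}
Assume $g\geq3$.

(i) Let $B:V\times V\rightarrow\R$ be bilinear, with $B(a,b)-B(b,a)\in aV+bV$ for all $a,b$. Then there is $L\in{\rm End}\,V$ such that $B(a,b)-aL(b)$ is symmetric.

(ii) If $L\in{\rm End}\,V$ and $aL(b)$ is symmetric in $a,b$, then $L$ is a multiple of the identity.
\end{lemm}

\begin{proof}
(ii) If $aL(b)=bL(a)$ in $\Sym^2V$ with $a,b$ independent, then $L(a)$ is proportional to $a$. This holds for all $a$, which proves (ii).

(i) By Pieri's formula, the ${\rm GL}(V)$-module $\Hom(\bigwedge^2V,\Sym^2V)$ is the sum of two irreducible modules, of highest weights $(2,0,\ldots,0,-1,-1)$ and $(1,0,\ldots,0,-1)$. The maps $\beta$ such that $\beta(a,b)\in aV+bV$ for all $a,b$ form a submodule. It is proper, since for a basis $(a_j)$ of $V$ it does not contain $(a_1^*\wedge a_2^*)\otimes a_3^2$. It contains the submodule formed by the maps $aL(b)-bL(a)$, which is nonzero by (ii). These two submodules are therefore equal.
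\end{proof}

The second lemma is where the quadratic dependence on the dimension comes from.

\begin{lemm}\label{lescalar}
Let $2m\leq g$ and $2\rho<m^2$. Let $F:E\rightarrow\R$ be a linear map such that, for every subspace $W_1\subset V$ of dimension $m$, the induced map $W_1V\rightarrow\R/W_1V$ has rank at most $\rho$. Then, for a general pair $(W,x)\in{\rm Grass}(2m-1,V)\times V$,
\begin{equation}\label{eqscalar}
F(x^2)\in\Q x^2+WV+F(WV).
\end{equation}
\end{lemm}

\begin{proof}
Condition (\ref{eqscalar}) is an equality of two ranks, so it either holds for general pairs or fails for general pairs. Assume that it fails. Let $W'\subset V$ be general of dimension $2m$. Then (\ref{eqscalar}) fails for general $(W,x)$ with $W\oplus\Q x=W'$. For such a pair, there is a linear form $\xi$ on $\R$ such that
$$\xi\big(\Q x^2+WV+F(WV)\big)=0,\qquad\xi(F(x^2))=1.$$
Let $\lambda\in W'^*$ be defined by $\lambda_{\mid W}=0$ and $\lambda(x)=1$. We view the elements of $\Sym^2W'$ as quadratic forms on $W'^*$. As $\Sym^2W'=WW'\oplus\Q x^2$, we have
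$$\xi(z)=0,\qquad \xi(F(z))=z(\lambda)\qquad\text{for all }z\in\Sym^2W'.$$
The forms $\lambda$ obtained in this way are Zariski dense in $W'^*$. We conclude that
\begin{equation}\label{eqinj}
z\in\Sym^2W'\ \text{ and }\ F(z)\in\Sym^2W'\quad\Longrightarrow\quad z=0.
\end{equation}

Now write $W'=W_1\oplus W_2$ with $\dim W_1=\dim W_2=m$. Using a monomial basis of $E$, one sees that $W_1V\cap W_2V=W_1W_2$. This space has dimension $m^2$ and is contained in $\Sym^2W'$. For $j=1,2$, the condition $F(z)\in W_jV$ has codimension at most $\rho$ in it. Since $2\rho<m^2$, there is a nonzero $z\in W_1W_2$ with $F(z)\in W_1W_2$. This contradicts (\ref{eqinj}).
\end{proof}

\section{Proof of Theorem \ref{theoorbit}\label{secproof}}

Adding a constant point if necessary, we may assume $k\geq2$. The inequality $k\leq m^2/4+1$ gives
\begin{equation}\label{eqnum}
2(2k-3)<m^2,\qquad 2k-2<\frac{m(m+1)}{2}.
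\end{equation}
Suppose that the theorem is false. Then there are a smooth connected projective curve $C$ and morphisms $f_1,\ldots,f_k:C\rightarrow A$, not all constant, such that the cycles $Z_y=\sum_in_i\{f_i(y)\}$, $y\in C(\Omega)$, all have the same class.

\subsection{Reduction to the totally degenerate case}

Let $\Omega_0\subset\Omega$ be a countable algebraically closed field over which the polarized variety $A$, the curve $C$ and the $f_i$ are defined. Fix $y_0\in C(\Omega_0)$. Chow groups inject under extensions of algebraically closed fields. Hence $Z_y$ and $Z_{y_0}$ have the same class over $\Omega_0$ for all $y\in C(\Omega_0)$. As $\Omega$ is uncountable, $C(\Omega)$ contains a point which is generic over $\Omega_0$. So the same equality holds for the generic point of $C$, over the algebraic closure of $\Omega_0(C)$. It follows that the class of $Z_y$, $y\in C(K')$, is constant for every algebraically closed extension $K'$ of $\Omega_0$.

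By Lemma \ref{legeneric}, both $A$ and $A_0$ lie over the generic point of $\mathcal{A}_g\otimes\mathbb{F}$. The field $K$ is algebraically closed of uncountable transcendence degree. So there is an embedding $\Omega_0\hookrightarrow K$ under which $A$ becomes isomorphic to $A_0$. From now on we assume that $A=A_0$ and that $C$ and the $f_i$ are defined over $K$.

\subsection{The maps $F_e$}

Let $\Gamma$, $\tau_i$, $v_i(e)$ be given by Lemma \ref{lecurves}. For each vertex $s$, choose lifts $c_{i,s}\in\Hom(V,\R)$ of the $\tau_i(s)$. For an oriented edge $e$ with origin $s$, define
$$B_e(a,b)=\sum_{i=1}^kn_i\,c_{i,s}(a)\,v_i(e)(b)\in\R,\qquad a,b\in V.$$
Apply Corollary \ref{cororel} to a plane $W=\langle a,b\rangle$ and take the component in $\R/WV$. We find that $B_e(a,b)-B_e(b,a)\in aV+bV$. By Lemma \ref{lesym}(i), there are $L_e\in{\rm End}\,V$ and a linear map $F_e:E\rightarrow\R$ such that
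$$F_e(ab)=B_e(a,b)-aL_e(b).$$
We are free to modify $F_e$ by a scalar map. Define also $R_e=R_{\bar e}:E\rightarrow\R$ by
$$R_e(ab)=l(e)\sum_{i=1}^kn_i\,v_i(e)(a)\,v_i(e)(b).$$
The image of $R_e$ is contained in the line $\Q\,l(e)$.

\begin{lemm}\label{leF}
(i) For each vertex $s$, the map $\sum_{o(e)=s}F_e$ is scalar.

(ii) For each oriented edge $e$, the map $F_e+F_{\bar e}+R_e$ is scalar.

(iii) For each vertex $s$ and each $W\subset V$ of dimension $\geq2$, there is a subspace $S_s(W)\subset\R$ containing $WV$, with $\dim S_s(W)/WV\leq2k-3$, such that $F_e(WV)\subset S_s(W)$ for all $e$ with origin $s$.
\end{lemm}

\begin{proof}
(i) By (\ref{eqbal}), $\sum_{o(e)=s}B_e=0$. So $\sum_{o(e)=s}F_e(ab)$ has the form $aL(b)$. It is symmetric, and Lemma \ref{lesym}(ii) applies.

(ii) Let $s=o(e)$ and $s'=o(\bar e)$. There are $\nu_i\in M$ such that
$$c_{i,s'}(a)=c_{i,s}(a)+l(e)\,v_i(e)(a)+a\nu_i.$$
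As $v_i(\bar e)=-v_i(e)$, we get
$$B_e(a,b)+B_{\bar e}(a,b)+R_e(ab)=-a\sum_in_i\,v_i(e)(b)\,\nu_i.$$
So $(F_e+F_{\bar e}+R_e)(ab)$ also has the form $aL(b)$, and we conclude as before.

(iii) Let $\mathcal{V}\subset(V^*)^k$ be spanned by the tuples $(n_iv_i(e))_i$ with $o(e)=s$. By Corollary \ref{cororel} and the linearity of $\pi_W$ in its first argument, Proposition \ref{prodim} applies to $\mathcal{V}$ and the $c_{i,s}$. It gives $B_e(a,b)\in S_s(W)$ for $a\in W$, $b\in V$. Finally $aL_e(b)\in WV$.
\end{proof}

\subsection{End of the proof}

By Lemma \ref{leF}(iii) and the first inequality in (\ref{eqnum}), each $F_e$ satisfies the assumption of Lemma \ref{lescalar} with $\rho=2k-3$. Choose a general $W\subset V$ of dimension $2m-1$, and write $S_s=S_s(W)$. Since $g\geq3m-1$, we have
$$\dim E/WV=\dim\Sym^2(V/W)\geq\frac{m(m+1)}{2}>2k-2.$$
So none of the finitely many spaces $S_{o(e)}+\Q\,l(e)$ contains $E$. The squares span $E$, hence a general $x\in V$ satisfies
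\begin{equation}\label{eqx}
x^2\notin S_{o(e)}+\Q\,l(e)\quad\text{for all oriented edges }e.
\end{equation}
We choose $x$ so that (\ref{eqscalar}) also holds for all the $F_e$. Modifying $F_e$ by a scalar map does not change the space $WV+F_e(WV)$. We can therefore normalize each $F_e$ so that
\begin{equation}\label{eqnorm}
F_e(x^2)\in WV+F_e(WV)\subset S_{o(e)}.
\end{equation}

We claim that the scalar maps in Lemma \ref{leF} are now zero. By (\ref{eqnorm}), the map $\sum_{o(e)=s}F_e$ sends $x^2$ into $S_s$. It is scalar, so it vanishes by (\ref{eqx}). Next, let $e$ have origin $s$. Lemma \ref{leF}(ii) gives
$$F_{\bar e}(WV)\subset WV+F_e(WV)+\Q\,l(e)\subset S_s+\Q\,l(e).$$
By (\ref{eqnorm}) for $e$ and $\bar e$, the scalar map $F_e+F_{\bar e}+R_e$ sends $x^2$ into $S_s+\Q\,l(e)$. It vanishes by (\ref{eqx}), and the claim is proved.

We now sum over all edges, with one orientation chosen for each:
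$${\sum}'R_e=-{\sum}'(F_e+F_{\bar e})=-\sum_s\sum_{o(e)=s}F_e=0.$$
Evaluating at $a^2$, for $a\in V$, gives the equality of real numbers
$${\sum}'\,l(e)\sum_{i=1}^kn_i\,\big(v_i(e)(a)\big)^2=0.$$
The $l(e)$ and the $n_i$ are positive, so all the slopes $v_i(e)$ vanish. By Lemma \ref{lecurves}(ii), all the $f_i$ are constant. This contradiction proves Theorem \ref{theoorbit}.\qed

\section{Further discussion}

We do not expect the constant $1/36$ to be optimal, and the bound is not sharp for small $k$. For instance, Theorem \ref{theoorbit} excludes hyperelliptic curves only for $g\geq5$, while $g\geq3$ suffices over $\mathbb{C}$ by \cite{pirola}.

The main open problem is the order of growth, which we have not determined. Over $\mathbb{C}$, the Gauss map of a smooth theta divisor is finite of degree $g!$. The inverse image of a general line shows that the gonality is at most $g!$, which is very far from Theorem \ref{theogon}.

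\begin{question}
Does the gonality of a very general principally polarized abelian variety grow exponentially with the dimension?
\end{question}

We have not been able to prove any bound growing faster than $g^2$, in any characteristic. The method of this paper cannot give one as it stands. It uses the relations of Corollary \ref{cororel} only through Proposition \ref{prodim}, and this gives no information on $E$ once $2k-3\geq\dim E=g(g+1)/2$. A better estimate would have to use more than the dimension of the span in Lemma \ref{lespan}.

\begin{thebibliography}{99}
\bibitem{alzatipirola} A. Alzati, G. P. Pirola. Rational orbits on three-symmetric products of abelian varieties. Trans. Amer. Math. Soc. 337 (1993), 965--980.
\bibitem{bpr} M. Baker, S. Payne, J. Rabinoff. On the structure of non-Archimedean analytic curves, in {\it Tropical and non-Archimedean geometry}, Contemp. Math. 605, Amer. Math. Soc. (2013), 93--121.
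\bibitem{br} M. Baker, J. Rabinoff. The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves. Int. Math. Res. Not. (2015), no. 16, 7436--7472.
\bibitem{bdelu} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery. Measures of irrationality for hypersurfaces of large degree. Compos. Math. 153 (2017), 2368--2393.
\bibitem{bp} F. Bastianelli, N. Picoco. Covering gonality of symmetric products of curves and Cayley--Bacharach condition on Grassmannians. arXiv:2208.00990.
\bibitem{bl} S. Bosch, W. L\"utkebohmert. Degenerating abelian varieties. Topology 30 (1991), 653--698.
\bibitem{egfs} P. Engel, O. de Gaay Fortman, S. Schreieder. Matroids and the integral Hodge conjecture for abelian varieties. Preprint (2025).
\bibitem{faltingschai} G. Faltings, C.-L. Chai. {\it Degeneration of abelian varieties}. Springer, Berlin (1990).
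\bibitem{dejongoort} A. J. de Jong, F. Oort. Hyperelliptic curves in abelian varieties. J. Math. Sci. 82 (1996), 3211--3219.
\bibitem{lovasz} L. Lov\'asz. Flats in matroids and geometric graphs, in {\it Combinatorial surveys}, Academic Press, London (1977), 45--86.
\bibitem{martin} O. Martin. On a conjecture of Voisin on the gonality of very general abelian varieties. Adv. Math. 369 (2020), 107173.
\bibitem{mumford} D. Mumford. Rational equivalence of 0-cycles on surfaces. J. Math. Kyoto Univ. 9 (1969), 195--204.
\bibitem{muniz} \'A. Mu\~niz-Brea. Dimensionality of tropical Chow groups. arXiv:2408.12417.
\bibitem{pirola} G. P. Pirola. Curves on generic Kummer varieties. Duke Math. J. 59 (1989), 701--708.
\bibitem{sheridansmith} N. Sheridan, I. Smith. Lagrangian cobordism and tropical curves. J. Reine Angew. Math. 774 (2021), 219--265.
\bibitem{voisin} C. Voisin. Chow rings and gonality of general abelian varieties. arXiv:1802.07153; Ann. H. Lebesgue 1 (2018), 313--332. (Statements are numbered as in the first arXiv version.)
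\bibitem{zharkov} I. Zharkov. $C$ is not equivalent to $C^-$ in its Jacobian: a tropical point of view. arXiv:1305.4595.
\end{thebibliography}
\end{document}
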